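\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sH}{\mathsf{H}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent(#1$^\circ$)\ }

\begin{document}

\title[Space-time regularity in the Signorini problem]{Optimal Space-Time
Regularity outside a Zero-Dimensional Set of Times\\ in the Parabolic
Signorini Problem}
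\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions of the parabolic Signorini problem with a smooth
obstacle are $C^{3/2}$ jointly in space and time at every point outside a
set of times of Hausdorff and packing dimension zero. This holds in all
dimensions and without monotonicity in time. For obstacles in
$H^{\ell,\ell/2}$ the exceptional times have dimension $O(n/\ell)$, which is
optimal up to an absolute constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $\tilde Q_1=B_1\times(-1,1)\subset\R^n\times\R$. We study
bounded solutions of the \emph{parabolic Signorini problem}
\begin{align}
\Delta v-\partial_tv=0&\quad\text{in }\tilde Q_1\cap\{x_n>0\},\label{eq:1}\\
v\ge\phi,\quad \partial_{x_n}v\le0,\quad(v-\phi)\partial_{x_n}v=0
&\quad\text{on }\tilde Q_1'=\tilde Q_1\cap\{x_n=0\},\label{eq:2}
\end{align}
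where $\phi$ is a given \emph{thin obstacle}. The problem models diffusion
through a semipermeable membrane and the control of temperature at a boundary
\cite{DL}.

Danielli, Garofalo, Petrosyan and To \cite[Theorem~9.1]{DGPT} proved that
$v\in H^{3/2,3/4}_{\rm loc}$ up to $\{x_n=0\}$; see \cite{AS} for variable
coefficients. The exponent $3/2$ in space is attained by
$\Re(x_1+ix_n)^{3/2}$. The exponent $3/4$ in time is not optimal. Petrosyan
and Zeller \cite{PZ} showed that $\partial_tv$ is bounded, and H\"older
continuous at regular free boundary points. Athanasopoulos, Caffarelli and
Milakis \cite{ACM} proved the continuity of $(\partial_t(v-\phi))^+$, and the
H\"older continuity of $\partial_tv$ where the coincidence set has positive
density. On the other hand, $\partial_tv$ can jump: the solution that equals
$-t-x_n^2/2$ for $t\le0$ sticks to the zero obstacle at $t=0$
\cite[Remark~12.8]{DGPT}. This leaves two questions:
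\begin{itemize}
\item at which points is $v$ as regular in time as it is in space?
\item at how many times does this fail?
\end{itemize}

\subsection{Overview of the main results}
We say that $v$ is \emph{$C^{3/2}$ at $X_0$} if there are $\xi_0\in\R^{n+1}$
and $C$ such that
\[
|\nabla_{x,t}v(X)-\xi_0|\le C|X-X_0|^{1/2}\quad
\text{for all $X=(x,t)$ near $X_0$ with $x_n>0$.}
\]
Here $|\cdot|$ is the \emph{Euclidean} norm of $\R^{n+1}$. Let
$\E(v)\subset\tilde Q_1'$ be the set of points at which $v$ is not $C^{3/2}$,
and let $\T(v)\subset(-1,1)$ be its projection on the time axis.

\begin{theorem}[Optimal space-time regularity]\label{thm:main}
Let $v$ solve \eqref{eq:1}--\eqref{eq:2} with $\phi\in C^\infty$. Then $v$ is
$C^{3/2}$ at every point $(x,t)$ with $t\notin\T(v)$, and $\T(v)$ has
Hausdorff and packing dimension zero.

More generally, if $\phi\in H^{\ell,\ell/2}$ with $\ell\ge4$, then $\T(v)$ has
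packing dimension at most $400\,n/\ell$.
\end{theorem}

The exponent $3/2$ is optimal by the first example above. The other
assertions are sharp as well (Proposition~\ref{prop:ex}). For smooth obstacles
$\T(v)$ can be uncountable. For obstacles in $H^{\ell,\ell/2}$ its dimension
can be arbitrarily close to $\min\{1,(n-1)/\ell\}$, and if $\ell<n-1$ then
$\partial_tv$ can jump at every time in an interval. We do not determine the
best constant in place of $400$. Also, the regularity is pointwise: we do not
claim that the constant $C$ is uniform on a time slice.

We first describe $\E(v)$ (Theorem~\ref{thm:dich}). It consists of those
singular points of frequency $2$ at which $\partial_t(v-\phi)$ has a sign to
leading order and decays more slowly than any power. In particular, if
$\partial_tv$ is H\"older continuous at a point with some exponent, then $v$
is $C^{3/2}$ there.

To count the exceptional times one would like to apply Sard's theorem.
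However, $v$ has no Taylor expansion of high order at the points of $\E(v)$.
We therefore expand, instead of the solution, the \emph{condition} that a
nearby point be exceptional. We show that in the past of an exceptional point
the free boundary is smooth, with losses smaller than any power of the scale.
We deduce that nearby exceptional points solve a system of polynomial
equations up to an error of arbitrarily high order. Time is almost constant on
the components of the solution set of this system, and their number is
bounded.

\subsection{Related problems}
For the classical parabolic obstacle problem in one space dimension, the time
derivative is continuous at almost every time \cite{BDM}. The known results on
singular times in the Signorini problem assume $\partial_tv>0$. Under this
assumption the free boundary is regular at almost every time if $n=2$
\cite{FR} and, by the recent work of Carducci, Colombo and Torres-Latorre
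\cite{CCT}, if $n\le4$. The latter paper follows the approach of Figalli,
Ros-Oton and Serra \cite{FRS} to the Stefan problem, and identifies the points
of frequency $2$ as the obstruction in higher dimensions. The preprint
\cite{Z} concerns zero-dimensional singular times for the classical obstacle
problem, and is not used here.

Our last step is in the spirit of Yomdin's quantitative Sard theory \cite{YC}.
Other borrowed ideas are credited where they appear.

\subsection{Structure of the paper}
\begin{itemize}
\item Sections~\ref{sec:not} and~\ref{sec:known} contain the notation and the
results that we quote.
\item Section~\ref{sec:gauss} proves two estimates for the linearized problem.
\item Section~\ref{sec:point} characterizes $\E(v)$.
\item Section~\ref{sec:past} studies the free boundary in the past of an
exceptional point.
\item Section~\ref{sec:struct} derives the polynomial equations and proves
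Theorem~\ref{thm:main}.
\item Section~\ref{sec:ex} contains the examples.
\end{itemize}

\section{Notation and preliminaries}\label{sec:not}

We write $x=(x',x_n)$, $|X|_p=(|x|^2+|t|)^{1/2}$,
$Q_\rho=B_\rho\times(-\rho^2,0]$ and
$\tilde Q_\rho=B_\rho\times(-\rho^2,\rho^2)$. A superscript $+$ or $'$ denotes
the intersection with $\{x_n>0\}$ or with the \emph{thin space} $\{x_n=0\}$.
All functions are even in $x_n$. The classes $H^{\ell,\ell/2}$ and $W^{2,1}_2$
are those of \cite[\S2.2]{DGPT}. The \emph{coincidence set} is
$\Lambda=\{v=\phi\}\cap\{x_n=0\}$, and the \emph{free boundary} $\Gamma$ is
its boundary in the thin space. A \emph{global solution} is a solution in
$\R^n$ times an interval, with zero obstacle and at most polynomial growth.

Let $\sH$ be the space of even functions in
$L_2(\R^n,(4\pi)^{-n/2}e^{-|y|^2/4}dy)$, with norm $\|\cdot\|$ and product
$\langle\cdot,\cdot\rangle$. The corresponding Sobolev space $\sH^1$ embeds
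compactly in $\sH$, and $\sH^{-1}$ is its dual. The operator
$L=-\Delta+\frac y2\cdot\nabla$ has eigenvalues $j/2$, $j\ge0$. Let $\Pi_j$ be
the spectral projections, and put $\Pi=\Pi_0+\Pi_1$. The range of $\Pi$ is
spanned by $1,y_1,\dots,y_{n-1}$. We fix
$\psi_1,\dots,\psi_n\in C_0^\infty(\{|y_n|>1\})$ such that
$\Pi\psi_1,\dots,\Pi\psi_n$ are orthonormal, and write
$\lambda\cdot\psi=\sum\lambda_j\psi_j$.

For a function $u$ and a thin point $Y$ we set
\[
u^Y(y,\tau)=\rho^{-2}u\big(Y+(\rho y,-\rho^2)\big),\qquad\rho=e^{-\tau/2}.
\]
The phrase \emph{at scale $\rho$} means at $\tau=-2\log\rho$. In these
variables the heat operator becomes $\A_0=\partial_\tau+L-1$. We identify a
parabolically $2$-homogeneous caloric polynomial $p$ with $p(\cdot,-1)$, so
that $Lp=p$.

\section{Known regularity results}\label{sec:known}

By \cite[Theorem~9.1]{DGPT}, \cite[Theorem~1.1 and Lemma~2.2]{PZ} and the
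usual interpolation of the lower order terms,
\begin{multline}\label{eq:est}
\|\partial_tv\|_{L_\infty(Q_{1/2})}+\|v\|_{H^{3/2,3/4}(Q^+_{1/2})}
+\|v\|_{W^{2,1}_2(Q^+_{1/2})}\\
\le C\big(\|v\|_{L_2(Q_1)}+\|\phi\|_{H^{4,2}(Q_1')}\big).
\end{multline}

Let $u_1,u_2$ satisfy \eqref{eq:2} with zero obstacle, and
$(\partial_t-\Delta)u_i=f_i$ for $x_n\ne0$. Then
$(\partial_t-\Delta)(u_1-u_2)^\pm\le|f_1-f_2|$. This applies to difference
quotients, and hence to derivatives, in directions tangent to the thin space
\cite[Lemma~2.1]{PZ}. If $w\ge0$ is subcaloric with polynomial growth, then
for compact $K\subset\R^n$ and any $q>0$,
\begin{align}
\sup_{\rho K\times[-\rho^2/2,\,\rho^2/2]}w&\le C_K\|w(\rho\,\cdot,-\rho^2)\|,
\label{eq:submean}\\
\sup_{Q_{\rho/2}}w&\le C_q\Big(\frac1{|Q_\rho|}\int_{Q_\rho}w^q\Big)^{1/q}.
\label{eq:Lq}
\end{align}
The first inequality is the sub-mean value property followed by
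Cauchy--Schwarz, and the second is in \cite[Chapter~VI]{Lie}. The use of small
$q$ to disregard a neighborhood of the thin space goes back at least to
\cite{FJ}.

We also use the following \emph{positivity lemma} \cite[Lemma~11.5]{DGPT}. Let
$h$ be continuous in $Q_1$ and nonnegative on a closed thin set, outside of
which $(\Delta-\partial_t)h\le\epsilon$. If $h\ge-\epsilon$, if $h\ge\delta>0$
for $|x_n|\ge c_n$, and if $\epsilon\le\epsilon(\delta,n)$, then $h\ge0$ in
$Q_{1/2}$.

\subsection{Free boundary points}\label{sub:fb}
Let $\phi\in H^{\ell,\ell/2}$, $\ell\ge4$, and $0\in\Gamma$. As in
\cite[Proposition~4.4]{DGPT} we put
\[
u=\zeta(x)\,(v-\phi-\tilde q+q).
\]
Here $q$ is the Taylor polynomial of $\phi$, $\tilde q$ is its even caloric
extension, and $\zeta$ is an even cutoff function. The function $u$ satisfies
\eqref{eq:2} with zero obstacle. For $x_n\ne0$ the function
$f=(\partial_t-\Delta)u$ satisfies $|f|\le C|X|_p^{\ell-2}$, and
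$\nabla_{x,t}f$ is bounded near $0$. Since $v-u\in H^{4,2}$ near $0$, the
function $v$ is $C^{3/2}$ at $0$ if and only if $u$ is.

The frequency $\kappa$ of the point lies in $\{3/2,2\}\cup[3,\ell]$. The gap
below $2$ is \cite[Proposition~10.8]{DGPT}. The gap $(2,3)$ is
\cite[Theorem~3.1]{Col}, based on \cite{FS}; see also \cite{CCT}. The
following statements are in \cite{DGPT}. The bounds extend to $t>0$ by
\eqref{eq:submean}.
\begin{enumerate}
\item[(a)] If $\kappa=3/2$, the blowups are multiples of
$\Re(x'\cdot e+i|x_n|)^{3/2}$. These are the only homogeneous global solutions
with degree in $(1,2)$ (Proposition~8.5).
\item[(b)] If $\kappa\ge3$, then $|u|\le C|X|_p^3$ (Theorem~6.3, integrated as
in Lemma~9.2).
\item[(c)] If $\kappa=2$, then $|u|\le C|X|_p^2$, and the blowup is a
$2$-homogeneous caloric polynomial $p$ that is nonnegative and not identically
zero on the thin space (Theorem~12.6). Moreover, $\|u^X-p\|$ at scale $\rho$
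tends to $0$ as $\rho\to0$ and $X\to0$ through points of frequency $2$
(Monneau's formula, as in the proof of Theorem~14.4).
\end{enumerate}

\subsection{Smoothness near the model solutions}
We call $1$, $-|x_n|$ and $\Re(x'\cdot e+i|x_n|)^{3/2}$, $|e|=1$, the
\emph{models}.

\begin{proposition}\label{prop:eps}
There are $\epsilon_0,c_0>0$ and $C_m$, depending only on $n$ and $m$, with
the following property. Let $u$ be a solution with zero obstacle that is
uniformly within $\epsilon_0$ of a model in $\tilde Q_1$. Then on
$\tilde Q'_{c_0}$ we have, respectively,
\[
u>0,\qquad u=0,\qquad\text{or}\qquad u=(\vartheta^+)^{3/2},
\]
where $\vartheta$ is smooth in $(x',t)$, $\partial_e\vartheta\ge c_0$ and
$\|\vartheta\|_{C^m}\le C_m$.
\end{proposition}

In the second case $\partial_{x_n}u<0$ by \eqref{eq:est} and interpolation.
The third case is the quantitative form of the known regularity of the regular
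set. Indeed, $\partial_tu=O(\epsilon_0)$ by \eqref{eq:Lq} and interior
estimates, so the positivity lemma gives a cone of monotonicity in space-time.
The free boundary is then a $C^{1,\alpha}$ graph in space and time
\cite[Corollary~3.3]{PZ}. By the higher order boundary Harnack principle of
\cite{BSZ}, this graph is smooth and $u/\partial_eu$ is smooth up to it, with
universal bounds. This quotient vanishes on the graph with slope $2/3$ in the
direction $e$, because the frequency is $3/2$. Integrating $\partial_e\log u$
gives the stated form.

\section{Estimates in Gaussian spaces}\label{sec:gauss}

Fix $p$ as in \S\ref{sub:fb}(c), and let $Z_p$ be the zero set of
$p(\cdot,-1)$ in $\{y_n=0\}$. It is empty or a subspace of codimension at
least $2$ in $\R^n$. Hence $C_0^\infty(\R^n\setminus Z_p)$ is dense in
$\sH^1$.

\begin{definition}
Let $K\subset\R^n\setminus Z_p$ be compact. A function
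$w\in C(I;\sH)\cap L_2(I;\sH^1)$ is a \emph{Jacobi field, free on $K$}, with
source $f\in L_2(I;\sH^{-1})$, if $\A_0w=f$ near $K\times I$ and
\begin{equation}\label{eq:energy}
\tfrac12\tfrac d{d\tau}\|w\|^2\le\|w\|^2-\|\nabla w\|^2+\langle f,w\rangle .
\end{equation}
\end{definition}

We will meet two kinds of Jacobi fields. The first is the difference of two
solutions whose coincidence sets miss $K$. By \eqref{eq:submean}, the
coincidence set of a solution $g$ misses $K$ at time $\tau$ as soon as
$\|g-p\|$ is small enough at time $\tau-1$. The second is a continuous
function that vanishes on a closed thin set disjoint from $K$ and solves
$\A_0w=f$ outside that set. In this case \eqref{eq:energy} follows by testing
with $(w-\delta)^+-(w+\delta)^-$ and letting $\delta\to0$.

\begin{lemma}\label{lem:step}
For every $\epsilon>0$ there are $K$ and $C_\epsilon$ such that every Jacobi
field on $[\tau,\tau+s]$, $1\le s\le2$, that is free on $K$ satisfies
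\[
\|w(\tau+s)-e^{s(1-L)}w(\tau)\|\le\epsilon\|w(\tau)\|
+C_\epsilon\|f\|_{L_2(\sH^{-1})}.
\]
\end{lemma}

\begin{proof}
Otherwise, take $\tau=0$ and a sequence of counterexamples $w_j$, with $K_j$
exhausting $\R^n\setminus Z_p$ and constants $j$. By \eqref{eq:energy} we may
assume that $\|w_j(0)\|=1$ and $f_j\to0$, and $w_j$ is bounded in
$L_\infty(\sH)\cap L_2(\sH^1)$. We may also assume that $s_j\to s$ and
$w_j(0)\rightharpoonup w_0$.

The functions $\langle w_j,\zeta\rangle$,
$\zeta\in C_0^\infty(\R^n\setminus Z_p)$, are equicontinuous. So $w_j$
converges weakly in $\sH$, uniformly in time, and by the compact embedding it
converges strongly at almost every time, along a subsequence. By density the
limit is $w=e^{\tau(1-L)}w_0$. For almost every $s'<s$, \eqref{eq:energy}
gives $\limsup\|w_j(s_j)\|\le e^{s-s'}\|w(s')\|$. Letting $s'\to s$, we see
that $w_j(s_j)\to w(s)$ strongly. Since $e^{s_j(1-L)}w_j(0)\to w(s)$ strongly
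as well, we have a contradiction.
\end{proof}

\begin{lemma}\label{lem:bvp}
For every $\epsilon>0$ there are $K$ and $C_\epsilon$ with the following
property. Let $w$ be a Jacobi field on $[\tau_a,\tau_b]$,
$\tau_b-\tau_a\ge1$, that is free on $K$, and let
$w(\tau_a)=\lambda\cdot\psi+w'$. Then for $\tau_a\le\tau\le\tau_b$,
\[
\|w(\tau)\|\le C_\epsilon e^{\epsilon(\tau_b-\tau_a)}
\big(\|w'\|+\|f\|_{L_2(\sH^{-1})}\big)
+C_\epsilon e^{-(\tau_b-\tau)/4}\|\Pi w(\tau_b)\|.
\]
Also, $|\lambda|\le\|w(\tau_a)\|+\|w'\|$.
\end{lemma}

\begin{proof}
The last claim follows by applying $\Pi$. Divide the interval into steps of
equal length $s\in[1,2]$, and let $w_k$ be the value after $k$ steps. With
$\epsilon$ small and $C_\epsilon$ from Lemma~\ref{lem:step}, put
\[
a_k=\|\Pi w_k\|,\qquad
b_k=\|(1-\Pi)w_k\|+\epsilon^{-1}C_\epsilon\|f\|_{L_2(\sH^{-1})}.
\]
Then
\[
a_{k+1}\ge e^{s/2}a_k-\epsilon(a_k+b_k),\qquad
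b_{k+1}\le b_k+\epsilon(a_k+b_k).
\]
If $a_k\ge\sqrt\epsilon\,b_k$, then $a_{k+1}\ge e^{s/4}a_k$ and
$a_{k+1}\ge\sqrt\epsilon\,b_{k+1}$. So from the first such index on, $\|w_k\|$
is bounded by the second term of the estimate.

Before that index, $\|w_k\|\le2(1+2\epsilon)^kb_0$. If such indices exist,
then $a_0<\sqrt\epsilon\,b_0$, and therefore
\[
|\lambda|\le a_0+\|w'\|\le C\sqrt\epsilon\,|\lambda|
+C_\epsilon'(\|w'\|+\|f\|).
\]
Thus $b_0\le C_\epsilon''(\|w'\|+\|f\|)$. It remains to rename $\epsilon$ and
to use \eqref{eq:energy} between the steps.
\end{proof}

\section{Pointwise regularity in space and time}\label{sec:point}

\begin{theorem}[Characterization of the exceptional points]\label{thm:dich}
Let $\phi\in H^{\ell,\ell/2}$, $\ell\ge4$. Then $0\in\E(v)$ if and only if $0$
is a free boundary point of frequency $2$ and there is a function $m(\rho)$,
with $|m(\rho)|=\rho^{o(1)}$, such that as $\rho\to0$
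\begin{equation}\label{eq:ground}
\partial_tu(\rho x,\rho^2t)/m(\rho)\to1\quad
\text{locally uniformly in }\{x_n\ne0,\ t<0\}.
\end{equation}
In this case $\partial_tv$ is not H\"older continuous at $0$ with any
exponent.
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:ground} holds and that $\partial_tu$ is H\"older
continuous at $0$. Its limit $c$ cannot be zero, since $|m|=\rho^{o(1)}$. Then
$u(0,t)=ct+o(t)$, which contradicts $u(0,t)\ge0$.

It remains to show that $v$ is $C^{3/2}$ at $0$ in all other cases. If
$0\notin\Gamma$, this follows from the linear theory for the Dirichlet and
Neumann problems. Let $0\in\Gamma$, and recall that $|X|_p\le C|X|^{1/2}$ near
$0$.

\step1 If $\kappa\ge3$, then (b) and the rescaled estimate \eqref{eq:est} give
$|\nabla_{x,t}u|\le C|X|_p$.

\step2 Let $\kappa=3/2$. Along a sequence $\rho\to0$, the normalized
rescalings $u_\rho$ and their spatial gradients converge to those of
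$\Re(x'\cdot e+i|x_n|)^{3/2}$. By \eqref{eq:submean} and \eqref{eq:est} this
holds in full cylinders. The normalizing factor exceeds $\rho^{7/4}$, so
$\partial_tu_\rho\to0$ uniformly. The positivity lemma therefore applies to
the difference quotients of $u_\rho$ in the directions $(e,\pm1)$. It gives
$|\partial_tu|\le C\partial_eu$ near $0$.

Since $0\in\Gamma$, this monotonicity implies that the slice at time $t$
contains a free boundary point at distance at most $C|t|$ from the origin. At
that point $\nabla u=0$. By \eqref{eq:est}, $|\nabla u|\le C|X|^{1/2}$, and
the same bound follows for $\partial_tu$.

\step3 Let $\kappa=2$. By (c) and \eqref{eq:est}, $|\nabla u|\le C|X|_p$. Put
$w(y,\tau)=\partial_tu(\rho y,-\rho^2)$, $\rho=e^{-\tau/2}$. We apply
Lemma~\ref{lem:step} to difference quotients of $u$ in time, whose sources are
bounded in $\sH^{-1}$, and pass to the limit. For $1\le s\le2$ we obtain, as
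$\tau\to\infty$,
\begin{equation}\label{eq:wstep}
w(\tau+s)=e^{-sL}w(\tau)+o\big(\|w(\tau)\|+e^{-3\tau/4}\big).
\end{equation}
Let $\alpha_k=\|\Pi_0w(k)\|$, $\beta_k=\|\Pi_1w(k)\|$ and
$\gamma_k=\|(1-\Pi)w(k)\|+e^{-3k/4}$. Up to errors
$o(\alpha_k+\beta_k+\gamma_k)$,
\[
\alpha_{k+1}=\alpha_k,\qquad\beta_{k+1}=e^{-1/2}\beta_k,\qquad
\gamma_{k+1}\le e^{-3/4}\gamma_k.
\]
As in the lemma of Merle and Zaag \cite{MZ}, one of the three sequences
dominates. Indeed, if $\alpha_k/(\beta_k+\gamma_k)$ does not tend to $0$, then
it tends to $\infty$. If it does tend to $0$, the same alternative holds for
$\beta_k/\gamma_k$.

If $\alpha_k$ dominates, then $\alpha_{k+1}/\alpha_k\to1$. Then
\eqref{eq:wstep} and interior estimates give \eqref{eq:ground} with
$m=\Pi_0w$. If $\gamma_k$ dominates, then $\|w\|\le C\rho$.

Suppose that $\beta_k$ dominates. Then $w/\|w\|$ approaches the unit sphere of
the linear functions. Hence both $w^+$ and $w^-$ have Gaussian variance at
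least $c\|w\|^2$. We use the almost monotonicity formula of Edquist and
Petrosyan \cite{EP}. It states that if $w_\pm\ge0$ are bounded and continuous,
$w_+w_-=0$ and $(\Delta-\partial_t)w_\pm\ge-C$ near $0$, then
\[
\rho^{-4}\prod_\pm\int_{-\rho^2}^0\int_{\R^n}|\nabla(\zeta w_\pm)|^2\,G\,dx\,dt
\le C',
\]
where $G$ is the backward heat kernel. Apply this to the positive and negative
parts of the difference quotients of $u$ in time. Use the Gaussian Poincar\'e
inequality for $-\rho^2<t<-\rho^2/e$, and pass to the limit. The result is
$\|w\|^4\le C\rho^4$.

In the last two cases \eqref{eq:submean} gives $|\partial_tu|\le C|X|_p$, so
$v$ is $C^{3/2}$ at $0$.
\end{proof}

\section{Free boundary: The past of an exceptional point}\label{sec:past}

In this section and the next we fix a point $0\in\E(v)$ with blowup $p$, and
put $N=\ell/4$. Since Theorem~\ref{thm:main} is otherwise trivial, we assume
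$N\ge10$. We let $r\to0$. Constants may depend on $v$, $N$ and the point, but
not on $r$. The symbol $o(1)$ refers to $r\to0$ and is uniform in the other
variables. We put
\[
R=\log^2(1/r).
\]

Let $\hat U$ be the global solution with $\hat U=u$ at $t=-4r^2$, and set
\[
U(x,t)=r^{-4}\hat U(r^2x,r^4t).
\]
From now on all points are taken in these new coordinates. By the comparison
principle,
\[
|U(x,t)-r^{-4}u(r^2x,r^4t)|\le Cr^{\ell-4}(1+r|x|)^{\ell-2}.
\]
This error is negligible at scales $\rho\ge r^{N+1}$. Hence (c) and
\eqref{eq:ground} give, for $r^{N+1}\le\rho\le1/r$,
\begin{gather}
|U|\le C\rho^2\ \text{ in }Q_\rho,\qquad
\|U^X-p\|=o(1)\ \text{ at scale }\rho,\label{eq:F1}\\
|\partial_tU(\rho e_n,t)|\ge r^{o(1)}\quad\text{for }-2\rho^2\le t\le-\rho^2.
\label{eq:F2}
\end{gather}
In \eqref{eq:F1}, $X$ is the origin or any other point with $|X|\le r$ that
has frequency $2$ for $v$. Consider the region
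\[
\cR=\{(x',0,-\rho^2):\ r^N\le\rho\le2,\ |x'|\le2R\rho\}.
\]
We first show that no point of $\cR$ looks singular down to polynomially small
scales.

\begin{lemma}\label{lem:noquad}
There is $\eta\in(0,\|p\|/2)$ such that the following holds for every
$\delta\in(0,1/2)$ and all sufficiently small $r$. If
$Y=(x_Y,-\rho^2)\in\cR$, then $\|U^Y-p\|>\eta$ at some scale in
$[r^\delta\rho,1/r]$.
\end{lemma}

\begin{proof}
Suppose not. Choose $\epsilon=\epsilon(N)$ so that the factor
$e^{\epsilon(\tau_b-\tau_a)}$ in Lemma~\ref{lem:bvp} is at most $r^{-1/2}$ on
the range of scales $[r^{N+1},1/r]$. If $\eta$ is small, then $w=U^Y-U^0$ is a
Jacobi field between the scales $1/(2r)$ and $r^\delta\rho$, free on the
corresponding set $K$. At the first of these scales $\|w\|\le CRr$ by
\eqref{eq:est}, and at the second $\|w\|\le2\eta$.

Lemma~\ref{lem:bvp} gives $\|w\|\le Cr^{\delta/2}$ at the scale
$\bar\rho=r^{-\delta/8}\rho$. By \eqref{eq:submean},
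\begin{equation}\label{eq:per}
|U(\cdot+Y)-U|\le Cr^{\delta/2}\bar\rho^2\quad\text{in }Q_{\bar\rho/2}.
\end{equation}

We claim that $J=Y\cdot\nabla_{x,t}U$ obeys the same bound in
$Q_{\bar\rho/8}$. Let $X\in Q_{\bar\rho/4}$ satisfy
$|x_n|\ge r^{\delta/16}\bar\rho$. By interior estimates, the ninth derivative
of $s\mapsto U(X+sY)$ on $[0,9]$ is at most
\[
C\bar\rho^2(Rr^{\delta/16})^9\le Cr^{\delta/2}\bar\rho^2 .
\]
Its increments between consecutive integers are bounded by \eqref{eq:per}.
Polynomial interpolation gives $|J(X)|\le Cr^{\delta/2}\bar\rho^2$. The
remaining points form a fraction $Cr^{\delta/16}$ of $Q_{\bar\rho/4}$, and
there $|J|\le C\bar\rho^2$. Since $|J|$ is subcaloric, the claim follows from
\eqref{eq:Lq} with $q=1/8$.

Thus $|J|\le Cr^{\delta/4}\rho^2$ at the point $(se_n,-s^2)$, where
$s=r^\delta\rho$. At this point
$|x_Y\cdot\nabla U|\le CRr^\delta\rho^2$, while
$\rho^2|\partial_tU|\ge r^{o(1)}\rho^2$ by \eqref{eq:F2}. This is a
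contradiction.
\end{proof}

\begin{lemma}[Uniform regularity in $\cR$]\label{lem:models}
For every $Y=(x_Y,-\rho^2)\in\cR$ there are $s\in[r^{o(1)}\rho,\rho/10]$ and
$M\ge cs^2$ such that $M^{-1}U(Y+(sx,s^2t))$ is within $\epsilon_0/2$ of a
model in $\tilde Q_1$.
\end{lemma}

\begin{proof}
\step1 Let $g=U^Y$, and let $\W=\|\nabla g\|^2-\|g\|^2$ be its Weiss energy.
We have $\A_0g=\mu$, where $\mu\ge0$ is a measure on the coincidence set. By
the chain rule for convex functionals \cite[Lemme~3.3]{Bre},
\begin{equation}\label{eq:mono}
\begin{gathered}
\tfrac12(\|g\|^2)'=-\W,\qquad\tfrac12\W'=-\|\partial_\tau g\|^2,\\
\tfrac12(\|g-p\|^2)'=-\W-\langle\mu,p\rangle\le-\W .
\end{gathered}
\end{equation}
The polynomial $p_*=1+|y'|^2-(n-\frac12)y_n^2$ satisfies $Lp_*=p_*$. Testing
the equation with it gives
$\langle\mu,1+|y'|^2\rangle\le C\|\partial_\tau g\|$. Testing with $1$ and
with $y_i$, $i<n$, then gives $\|\Pi g\|\le C\|\partial_\tau g\|$. Hence
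\begin{equation}\label{eq:neg}
-\W\le\|\Pi g\|^2\le-C\W'.
\end{equation}
This is a form of the epiperimetric inequality for negative energies; compare
\cite{CSV,Shi}.

At scale $1/r$ we have $\|g-p\|=o(1)$. Let $\tau'$ be the first later time at
which $\|g-p\|=\eta$. Using Lemma~\ref{lem:noquad} with $\delta\to0$ slowly,
we see that the corresponding scale is at least $r^{o(1)}\rho$. By
\eqref{eq:mono} and \eqref{eq:neg},
\[
\eta^2/2\le2\int^{\tau'}\W^-\,d\tau\le C\,\W^-(\tau').
\]
By \eqref{eq:mono} and Cauchy--Schwarz, the frequency
$\kappa(\tau)=2\|\nabla g\|^2/\|g\|^2$ is nonincreasing. It follows that
\begin{equation}\label{eq:low}
0\le\kappa(\tau)\le2-c\quad\text{and}\quad\|g(\tau)\|\ge c
\qquad\text{for all }\tau\ge\tau'.
\end{equation}

\step2 We claim that there is $\Theta=\Theta(c,n)$ such that every interval of
length $\Theta$ beyond $\tau'$ contains a time at which $U(Y+\cdot)$, rescaled
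and normalized, is within $\epsilon_0/2$ of a model. Together with
\eqref{eq:low}, this proves the lemma.

If the claim fails, the monotonicity of $\kappa$ provides counterexamples
whose frequency varies by at most $1/j$ on $[-j,j]$, after a shift in $\tau$.
Normalize them by $\|g(0)\|=1$. The bound on the frequency makes them
precompact in $\sH$ at each time. By \eqref{eq:est} and \eqref{eq:submean}, a
subsequence converges to a nonzero global solution with constant frequency
$\kappa\le2-c$. Equality in Cauchy--Schwarz shows that the limit is
homogeneous of degree $\kappa$.

If $\kappa>1$, the limit is a multiple of the third model by (a). If
$\kappa\le1$, its gradient is constant in $\{x_n>0\}$, being continuous up to
the origin. The Signorini conditions then make it a positive multiple of $1$
or of $-|x_n|$. By \eqref{eq:submean} the convergence is uniform in
$\tilde Q_1$, which is a contradiction.
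\end{proof}

\section{Structure of the exceptional set}\label{sec:struct}

We keep the setting of Section~\ref{sec:past}. Put $g=U^0$,
$\tau_*=-\log4$ and $\tau_1=2N\log(1/r)$. Then $[\tau_*,\tau_1]$ corresponds
to the scales in $[r^N,2]$.

\subsection{A family of solutions}
Let $X=(\xi,\theta)$ be a thin point with $|X|\le r$, and let
$\lambda\in\R^n$. Fix a smooth function $\chi$ with $\chi(t)=0$ for $t\le-3$
and $\chi(t)=1$ for $t\ge-2$. For $t<-1$ put
\[
U_{X,\lambda}(x,t)=U\big((x,t)+\chi(t)X\big).
\]
For $t\ge-1$ let $U_{X,\lambda}$ be the global solution with initial datum
$U(X+(\cdot,-1))+\lambda\cdot\psi$. Since $\psi$ vanishes for $|x_n|\le1$,
this function solves the Signorini problem in $\{|x_n|<1,\ t>-2\}$. By
comparison,
\begin{equation}\label{eq:kick}
|U_{X,\lambda}-U(X+\cdot)|\le C|\lambda|\quad\text{for }t\ge-2 .
\end{equation}
We write $g_{X,\lambda}=(U_{X,\lambda})^0$. The next lemma chooses $\lambda$
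so that the origin remains almost singular.

\begin{lemma}\label{lem:family}
For small $r$ and every $|X|\le r$ there is $\lambda(X)$ such that
$g_X=g_{X,\lambda(X)}$ has the following properties:
\begin{enumerate}
\item[i)] $\Pi(g_X-g)(\tau_1)=0$;
\item[ii)] $\|g_X-g\|\le r^{1-o(1)}$ and $|g_X-g|\le r^{1-o(1)}$ for
$|y|\le4R$ and $\tau\le\tau_1+1$;
\item[iii)] $|\lambda(X)|\le r^{N/2-o(1)}$ if $X$ has frequency $2$ for $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F(X,\lambda)=\Pi(g_{X,\lambda}-g)(\tau_1)$ and
\[
\Omega=\Big\{(X,\lambda):\ \sup_{0\le\tau\le\tau_1}\|g_{X,\lambda}-g\|<1/R\Big\}.
\]
The map $F$ is continuous, and $\Omega$ is relatively open and bounded. On
$\overline\Omega$ all the $g_{X,\lambda}$ are within $o(1)$ of $p$. So
Lemma~\ref{lem:bvp} applies to their differences for every fixed $\epsilon$,
and its first factor can be replaced by $r^{-o(1)}$.

For $w=g_{X,\lambda}-g$ we have $\|w'\|\le Cr$ by \eqref{eq:est}. Hence
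\begin{equation}\label{eq:apriori}
|\lambda|+\sup_{0\le\tau\le\tau_1}\|g_{X,\lambda}-g\|\le r^{1-o(1)}
\quad\text{on }\overline\Omega\cap\{F=0\}.
\end{equation}
In particular $F\ne0$ on the relative boundary of $\Omega$. For
$w=g_{0,\lambda}-g_{0,\lambda'}$ we have $w'=0$. So $F(0,\cdot)$ is injective
on the slice $X=0$ of $\Omega$. As $F(0,0)=0$, its degree there is $\pm1$. By
the homotopy invariance of the degree, every slice of $\Omega$ contains a zero
$\lambda(X)$ of $F$. This proves i).

The first bound in ii) follows from \eqref{eq:apriori} and \eqref{eq:energy}.
For the second bound at scale $\rho$, apply \eqref{eq:submean} from the scale
$8R\rho$, which loses a factor $CR^2$. If $8R\rho>1$, use \eqref{eq:kick},
\eqref{eq:apriori} and \eqref{eq:est} instead.

If $X$ has frequency $2$, then $g_{X,0}=U^X$ is within $o(1)$ of $p$ on
$[0,\tau_1]$ by \eqref{eq:F1}. Lemma~\ref{lem:bvp} for $w=g_X-g_{X,0}$, with
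$w'=0$, gives $|\lambda(X)|\le r^{-o(1)}e^{-\tau_1/4}$. This is iii).
\end{proof}

\subsection{Straightening the free boundaries}
We work in $\cD_R=B_R\times[\tau_*,\tau_1]$. Let $\Lambda,\Gamma$ and
$\Lambda_X,\Gamma_X$ now denote the coincidence sets and free boundaries of
$g$ and $g_X$. We call a function \emph{tame} if it is smooth and its
derivatives of each fixed order are bounded by $r^{-o(1)}$.

By Lemmas~\ref{lem:models} and~\ref{lem:family}\,ii),
Proposition~\ref{prop:eps} applies near every point of $\cR$ to $U$ and to
$U_{X,\lambda(X)}$, with the same model. (For $t<-1$ the second function is
$U$ composed with a smooth map close to the identity, and the conclusion
transfers directly.) We obtain a number $\varrho=r^{o(1)}<1/2$ with the
following properties.
\begin{itemize}
\item $\Gamma$ is a smooth hypersurface of the thin space-time. If $e$ is its
spatial unit normal pointing out of $\Lambda$, then $y'=z+d\,e(z,\tau)$, with
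$(z,\tau)\in\Gamma$ and $|d|<\varrho$, defines tame coordinates near $\Gamma$.
\item Outside this neighborhood $\Lambda_X=\Lambda$. Inside it,
\[
g=(d^+)^{3/2}\beta,\qquad g_X=\big((d-\sigma_X(z,\tau))^+\big)^{3/2}\beta_X,
\]
where $\sigma_X$, $\beta^{\pm1}$ and $\beta_X^{\pm1}$ are tame.
\end{itemize}
By Lemma~\ref{lem:family}\,ii), $|\sigma_X|\le r^{2/3-o(1)}$. By interpolation
the same bound holds in every $C^m$.

Fix an even $\zeta\in C_0^\infty(-1,1)$ with $\zeta=1$ on $[-\frac12,\frac12]$,
and define
\[
a_X=\sigma_X\,e\,\zeta(d/\varrho)\,\zeta(y_n/\varrho),\qquad
\Psi_X(y,\tau)=(y+a_X(y,\tau),\tau).
\]
The diffeomorphism $\Psi_X$ maps $\Lambda$ onto $\Lambda_X$. Put
\[
h_X=g_X\circ\Psi_X-g,\qquad W_X=h_X-a_X\cdot\nabla g .
\]
The function $W_X$ is the good unknown of Alinhac \cite{Ali}. Since $a_X$ is
tangential, $W_X$ is continuous in $y$, vanishes on $\Lambda$, and has
$\nabla W_X\in L_2$. It is zero at $\tau_*$. Since $a_X=0$ on the support of
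$\psi$, its only discontinuity is the jump $\lambda(X)\cdot\psi$ at $\tau=0$.

We use the norm
\[
[w]_R=\sup_\tau\|w(\cdot,\tau)\|_{L_2(B_R)}+\|\nabla w\|_{L_2(\cD_R)}.
\]
We have $|h_X|\le r^{2/3-o(1)}$, and by \eqref{eq:est} the spatial second
derivatives of $h_X$ are bounded by $r^{-o(1)}$ in $L_2(\cD_R^+)$.
Interpolation gives
\begin{equation}\label{eq:small}
\|a_X\|_{C^2(\cD_R)}+[h_X]_R\le r^{1/4}.
\end{equation}

\subsection{Polynomial equations}
A family $F_X$, $|X|\le r$, in a normed space is called
\emph{$\alpha$-polynomial} if it is uniformly within $r^{\alpha-o(1)}$ of a
polynomial in $X$. The coefficients lie in that space, and the degree is
bounded independently of $r$. We record two facts.

First, let $I$ be Lagrange interpolation of a sufficiently high degree, at a
fixed unisolvent set of nodes scaled into the ball $|X|\le r$. Then $F$ is
$\alpha$-polynomial if and only if $\|F-IF\|\le r^{\alpha-o(1)}$. Note that
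$F-IF$ is a bounded linear combination of values of $F$.

Second, suppose that finitely many families are $\alpha$-polynomial and of
size at most $r^{1/4}$. Then any continuous multilinear expression in two or
more of them is $(\alpha+\frac14)$-polynomial. By Taylor's formula, the same
holds for a smooth function of bounded families that vanishes to second order
at zero.

\begin{proposition}\label{prop:poly}
The function $\lambda(X)$ is $\alpha$-polynomial for every $\alpha$.
\end{proposition}

\begin{proof}
Consider the following statement.
\begin{itemize}
\item[$(H_\alpha)$] For some constant $c>0$, the family $a_X$ is
$\alpha$-polynomial in $C^2(\cD_{cR})$, and $h_X$ is $\alpha$-polynomial in
the norm $[\,\cdot\,]_{cR}$.
\end{itemize}
It holds for $\alpha=1/4$ by \eqref{eq:small}. We assume $(H_\alpha)$ and put
$\alpha'=\alpha+1/4$. We will show that $\lambda$ is $\alpha'$-polynomial and
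that $(H_{\alpha'})$ holds. We write $R$ for $cR$. Thus $e^{-c'R}$ is smaller
than any power of $r$, for every $c'>0$.

\step1 \emph{The equation for $W_X$.} Outside $\Lambda_X$ we have
$\A_0g_X=\B_Xg_X$, where
\[
\B_X=\chi'(-e^{-\tau})\big(\theta\Delta+e^{-\tau/2}\xi\cdot\nabla\big)
\]
is linear in $X$. Dropping the index $X$ and changing variables, we obtain
\[
\big(\A_0+\A_1(a)-\B_X+\A_2(a,X)\big)(g+h)=0\quad\text{outside }\Lambda .
\]
Both $\A_1$ and $\A_2$ have the form
$\partial_i(A^{ij}\partial_j)+B^i\partial_i$. The coefficients of $\A_1$ are
linear in the $2$-jet of $a$. Those of $\A_2$ are smooth functions of this jet
and of $X$, and vanish to second order at zero.

Differentiating in $s$, at $s=0$, the equation satisfied by
$g(y+sa,\tau)$, we find $\A_1(a)g=-\A_0(a\cdot\nabla g)$ outside $\Lambda$.
Therefore
\begin{equation}\label{eq:W}
\A_0W=\B_Xg-(\A_1(a)-\B_X)h-\A_2(a,X)(g+h)\quad\text{outside }\Lambda .
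\end{equation}
The first term on the right is linear in $X$, and the others are at least
quadratic in $(a,h,X)$. So the right side is $\div F+F_0$, where $F$ and $F_0$
are $\alpha'$-polynomial in $L_2(\cD_R)$.

\step2 \emph{The final condition.} Let $\zeta_R$ be a cutoff function, equal
to $1$ on $B_{3R/4}$ and supported in $B_{7R/8}$. Let
$\varsigma=\zeta_R\,P\,e^{-|y|^2/4}$, where $P$ is one of
$1,y_1,\dots,y_{n-1}$. By Lemma~\ref{lem:family}\,i),
$\int(g_X-g)\varsigma\,dy$ at time $\tau_1$ is smaller than any power of $r$.
On the other hand,
\[
\int g_X\varsigma\,dy=\int(g+h)\,(\varsigma\circ\Psi)\det(\mathrm{Id}+\nabla a)\,dy .
\]
The expression $(\varsigma\circ\Psi)\det(\mathrm{Id}+\nabla a)$ equals
$\varsigma+\div(a\varsigma)$ up to terms quadratic in $a$. Hence
$\int(g_X-g)\varsigma$ equals $\int W\varsigma$ up to terms at least quadratic
in $(a,h)$. It follows that $\Pi(\zeta_RW)(\tau_1)$ is $\alpha'$-polynomial.

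\step3 \emph{The linear estimate.} Put $V=\zeta_R(W-IW)$ and
$\tilde\lambda=\lambda-I\lambda$. The set $\Lambda$ does not depend on $X$.
So $V$ vanishes on $\Lambda$ and solves $\A_0V=\div\tilde F+\tilde F_0$
outside it. The source is the sum of a part of size $r^{\alpha'-o(1)}$ in
$L_2$, and a part of size $r^{-o(1)}$ supported in $\{|y|\ge3R/4\}$.

Thus $V$ is a Jacobi field whose source has norm at most $r^{\alpha'-o(1)}$ in
$L_2(\sH^{-1})$. Since $V(\tau_*)=0$, \eqref{eq:energy} gives
$\|V\|\le r^{\alpha'-o(1)}$ for $\tau<0$. At $\tau=0$ the function $V$ jumps
by $\tilde\lambda\cdot\psi$. By step (2$^\circ$) and Lemma~\ref{lem:bvp} on
$[0,\tau_1]$,
\begin{equation}\label{eq:V}
|\tilde\lambda|+\sup_\tau\|V\|\le r^{\alpha'-o(1)}.
\end{equation}
In particular, $\lambda$ is $\alpha'$-polynomial.

To remove the Gaussian weight, we use the weight
$\omega=(1+|y|^2)^{-k}e^{-(|y|-R/2)^+}$, with $k=k(n)$ large. For $|y|\ge2k$
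it satisfies $|\nabla\omega|\le2\omega$ and $y\cdot\nabla\omega\le-k\omega$.
Test the equation with $V\omega$, truncating as in Section~\ref{sec:gauss}.
The drift term absorbs the zero order terms outside $B_{2k}$, and we obtain
\[
\frac d{d\tau}\int V^2\omega+\int|\nabla V|^2\omega
\le C\int_{B_{2k}}V^2+C\int\big(|\tilde F|^2+\tilde F_0^2\big)\omega .
\]
We have $\omega\le e^{-R/4}$ for $|y|\ge3R/4$, and $\omega\ge r^{o(1)}$ on
$B_{R/2}$. Integrating over an interval of length $O(\log(1/r))$ and using
\eqref{eq:V}, we find
\begin{equation}\label{eq:Wpoly}
[W-IW]_{R/2}\le r^{\alpha'-o(1)} .
\end{equation}

\step4 \emph{Recovering the free boundary.} On the thin set
$\{0\le d<\varrho/2\}$ we have $W=h-\sigma\,\partial_dg$, and $d^{-3/2}h$ is
tame. Hence $q_X=d^{-1/2}W_X$ is tame up to $d=0$, and
\[
q_X=-\tfrac32\beta\,\sigma_X\quad\text{on }\{d=0\}.
\]
Put $\tilde q=q-Iq$, which is tame as well. By \eqref{eq:Wpoly} and the trace
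inequality, $\|d^{1/2}\tilde q\|_{L_2}\le r^{\alpha'-o(1)}$.

Let $\delta>0$ and $m\ge1$. Approximate $\tilde q$ by its Taylor polynomials
on cubes of side $r^\delta$ adjacent to $\{d=0\}$, and use the equivalence of
norms on polynomials. This gives
\[
\|\sigma-I\sigma\|_{C^2(\Gamma\cap\cD_{R/3})}
\le r^{-C\delta-o(1)}\|d^{1/2}\tilde q\|_{L_2}+r^{m\delta-o(1)},
\qquad C=C(n).
\]
Since $\delta$ and then $m$ are arbitrary, $\sigma$ is $\alpha'$-polynomial in
$C^2$. Now $a$ depends linearly on $\sigma$, and $h=W+a\cdot\nabla g$. Hence
$(H_{\alpha'})$ holds on $\cD_{R/4}$.
\end{proof}

\subsection{Counting the exceptional times}

\begin{proposition}\label{prop:cover}
There is $D$ such that, for all small $r$, the times of the points $|X|\le r$
of frequency $2$ are covered by $D$ intervals of length $Dr^{N/20}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:poly}, there is a polynomial map $P$, of degree
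bounded independently of $r$, with $|\lambda-P|\le r^{N/2}$. By
Lemma~\ref{lem:family}\,iii), the points in question lie in
\[
\mathcal Z=\{X:\ |X|\le r,\ |P(X)|\le r^{2N/5}\}.
\]
This is a semialgebraic set of bounded complexity. So it has at most $C$
components, and any two points of a component can be joined within it by a
path of length at most $Cr$ \cite[Chapter~4]{YC}.

Put $s=r^{N/10}$. On $\mathcal Z$ we have $|\lambda(X)|\le r^{N/3}$. By
\eqref{eq:kick}, Lemma~\ref{lem:family}\,ii) and \eqref{eq:submean},
\begin{equation}\label{eq:close}
|U(X+\cdot)-U|\le r^{1/2}\rho^2\quad\text{in }Q_{4\rho},
\qquad X\in\mathcal Z,\ s\le\rho\le1/20 .
\end{equation}

We claim that if $X,Y\in\mathcal Z$ and $|X-Y|\le s$, then their times differ
by at most $s^{3/2}$. Suppose instead that $t_X-t_Y=\rho^2>s^{3/2}$, and put
$X_1=(\rho e_n,-\rho^2)$. By \eqref{eq:close},
\[
|U(X+X_1)-U(Y+X_1)|\le2r^{1/2}\rho^2 .
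\]
On the other hand, \eqref{eq:F1}, \eqref{eq:F2}, \eqref{eq:close} and interior
estimates give $|\partial_tU|\ge r^{o(1)}$ on the segment
$X+\{\rho e_n\}\times[-2\rho^2,-\rho^2]$, and $|\nabla U|\le C\rho$ near it.
So the same difference is at least
\[
r^{o(1)}\rho^2-Cs\rho\ge\big(r^{o(1)}-Cs^{1/4}\big)\rho^2 .
\]
This contradiction proves the claim.

Subdividing the paths into arcs of length at most $s$, we see that time varies
by at most $C(1+r/s)s^{3/2}\le Cs^{1/2}$ on each component of $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to the original coordinates. By Theorem~\ref{thm:dich} and
Proposition~\ref{prop:cover}, for every $X_0\in\E(v)$ there is an integer $j$
with the following property. For all $r<1/j$, the times of the points of
$\E(v)$ within Euclidean distance $r^5$ of $X_0$ are covered by $j$ intervals
of length $r^{N/20}$.

Let $\E_j$ be the set of points that have this property. It lies in a bounded
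subset of the thin space-time $\R^n$. So it is covered by $Cr^{-5n}$ balls of
radius $r^5$ centered on it. Its times are therefore covered by $Cjr^{-5n}$
intervals of length $r^{N/20}$, and have upper Minkowski dimension at most
$100\,n/N=400\,n/\ell$. Since $\E(v)=\bigcup_j\E_j$, the packing dimension of
$\T(v)$ obeys the same bound. If $\phi\in C^\infty$, we let $\ell\to\infty$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{proposition}\label{prop:ex}
Let $n\ge2$ and $\ell\ge4$. There are solutions for which the set of times at
which $\partial_tv$ is discontinuous
\begin{enumerate}
\item[i)] is uncountable, with $\phi\in C^\infty$;
\item[ii)] has Hausdorff dimension arbitrarily close to
$\min\{1,(n-1)/\ell\}$, with $\phi\in H^{\ell,\ell/2}$;
\item[iii)] contains an interval, with $\phi\in H^{\ell,\ell/2}$, provided
$\ell<n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 We start from a function with many critical values, following Whitney
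\cite{Whi}. For $\nu<1/2$ let $\mathcal C\subset[0,1]$ be the Cantor set of
the points $(1-\nu)\sum_ja_j\nu^{j-1}$, $a_j\in\{0,1\}$. On $\mathcal C$ put
$S=\sum_ja_js_j$, where $s_j=2^{-j^2}$ in case i) and $s_j=\nu^{\ell j}$
otherwise. Extend $S$ to each gap by a rescaled smooth step function, and by
constants outside $[0,1]$. Then $S$ is smooth in case i), and of H\"older
class $\ell$ otherwise. Moreover, $|S(y)-S(x)|\le C|y-x|^3$ for
$x\in\mathcal C$.

Let $T_0(x')=c\sum_{i=1}^{n-1}2^{i-1}S(x_i)$, where $c$ is chosen so that
$0\le T_0\le1$. In case i) the set $T_0(\mathcal C^{n-1})$ is uncountable. In
the other cases it has dimension
\[
\min\Big\{1,\frac{(n-1)\log2}{\ell\log(1/\nu)}\Big\},
\]
and it is an interval if $\nu^\ell=2^{1-n}$. This choice of $\nu$ is possible
when $\ell<n-1$.

Let $T_1\ge0$ be smooth, equal to $0$ near $[0,1]^{n-1}$ and to $3$ outside a
ball. For small $\delta$ put $T=\delta(1+T_0+T_1)$. Then
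\begin{equation}\label{eq:flat}
|T(y')-T(x')|\le|y'-x'|^3\quad\text{for }x'\in\mathcal C^{n-1},\ y'\in\R^{n-1}.
\end{equation}

\step2 Let $\Phi$ be the forward heat kernel of $\R^n$. Let $\chi_1$ be
smooth, with $0\le\chi_1\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. The kernel
\[
\tilde\Phi(x',t)=\Phi(x',0,t)\,\chi_1(t/|x'|^3)
\]
is smooth on $\R^{n-1}\times\R$, being flat at the origin. It vanishes for
$t\le0$ and has Gaussian decay in $x'$.

Given $\varpi$ with $\|\varpi\|_{C^4}\le\delta/2$, let $v$ be the solution in
$\R^n\times(0,3\delta)$ with zero initial datum and obstacle
\[
\phi=t-T(x')+\varpi .
\]
The obstacle is negative near $t=0$ and for large $|x'|$. Hence
$0\le v\le3\delta$ and $v=\Phi*\mu$, where $\mu=(\partial_t-\Delta)v\ge0$ is a
measure on the coincidence set.

We have $\tilde\Phi*\mu=(\mathcal K*v)|_{x_n=0}$, with the smooth kernel
$\mathcal K=(\partial_t-\Delta)[\tilde\Phi(x',t)\zeta(x_n)]$. Therefore
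$\|\tilde\Phi*\mu\|_{C^4}\le C\delta\sup|v|$. By comparison, $v$ is
$1$-Lipschitz as a function of $\varpi$ in the uniform norm. So for small
$\delta$ the map $\varpi\mapsto\tilde\Phi*\mu$ is a contraction of our ball in
$C^4$. Its fixed point is smooth, so $\phi$ is as regular as $T$.

\step3 For the fixed point we have, on the thin space,
\[
v-\phi=T(x')-t+(\Phi-\tilde\Phi)*\mu .
\]
Since $\Phi\ge\tilde\Phi$, the measure $\mu$ is supported in
$\{t\ge T(x')\}$. Let $x'\in\mathcal C^{n-1}$ and $t\le T(x')$. By
\eqref{eq:flat}, every $(y',s)$ in the support of $\mu$ satisfies
$t-s\le|x'-y'|^3$, and there $\Phi-\tilde\Phi$ vanishes. Hence
\[
(v-\phi)(x',0,t)=T(x')-t\quad\text{for }t\le T(x'),
\]
while $v-\phi\ge0$ at later times. So $\partial_tv$ is discontinuous at
$(x',0,T(x'))$ for every $x'\in\mathcal C^{n-1}$. A translation and a
parabolic rescaling, of a piece of the solution if necessary, place the
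example in $\tilde Q_1$.
\end{proof}

\end{document}
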